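\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{mainthm}{Main Theorem}

\theoremstyle{definition}
\newtheorem{exple}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\tX}{\widetilde{\mathcal{X}}}
\newcommand{\Fbar}{{\overline{F}}}
\newcommand{\an}{{\mathrm{an}}}
\newcommand{\pt}{{\mathrm{pt}}}
\newcommand{\pr}{{\mathrm{pr}}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Tors}{Tors}
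\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Torsion in Chow groups of quadrics over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We compute the torsion in the Chow groups of every smooth projective quadric over $\Q$.
In particular, these groups are finitely generated, and rational equivalence satisfies a Hasse principle.
The same holds over any number field, provided that the Witt indices of the quadratic form at the real places differ by at most $2$.
\end{abstract}

\maketitle

\section{Introduction}

Over an algebraically closed field the Chow group of a smooth projective quadric $Q$ is free, and it is generated by plane sections and linear subspaces.
Over other fields it acquires torsion, which reflects subtle properties of the quadratic form.
The description of this torsion is a long-standing open problem; see the introduction of \cite{Ka96}.

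There are two kinds of results in this direction.
Those of the first kind concern cycles of small dimension or codimension.
Swan \cite{Sw89} and Karpenko \cite{Ka90} proved that $\CH_0(Q)$ is torsion-free.
Karpenko determined the torsion in $\CH^2(Q)$, and bounded it in $\CH^3(Q)$ and, for forms of dimension greater than $8$, in $\CH^4(Q)$ (\cite{Ka90}, \cite{Ka96}).
Haution \cite{Ha13} gave conditions for the existence of torsion in $\CH_1(Q)$.
Results of the second kind concern special forms.
Rost and Karpenko--Merkurjev \cite{KM02} computed the whole Chow group of a Rost motive, and hence of every excellent quadric.
In general, however, the torsion can be infinite, already in codimension $4$ \cite{KM90}.

For quadrics over a number field the motivic analogue of the Bass conjecture (see \cite{Kahn}) predicts that the torsion is finite.
To our knowledge this was not known even over $\Q$.
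Borovoi, Semenov and Zhykhovich \cite{BSZ} showed that the motive of an anisotropic quadric over $\Q$ is a sum of twisted Rost motives and of a remainder of rank at most $8$.
The dimension of this remainder can be arbitrarily large, so the results above do not determine its Chow group.

In this article we solve the problem for all quadrics over $\Q$, and for a large class of quadrics over an arbitrary number field.

All quadratic forms are assumed to be non-degenerate.
Let $q$ be a form of dimension $n$ over a number field $F$, and let $Q$ be its projective quadric.
We write $q_v$ and $Q_v$ for their scalar extensions to the completion $F_v$, $i_W$ for the Witt index, and $\sgn_v q$ for the signature at a real place $v$.
Let $\Sigma(q)$ be the set of pairs of integers $(i,t)$ such that $t\ge 1$ and
\begin{equation}\label{sigma}
\begin{gathered}
i_W(q)\le i<i_W(q_v)\quad\text{for every finite place $v$},\\
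\dist(\sgn_v q,\ 2^{t+2}\Z)\le n-2i-2\quad\text{for every real place $v$}.
\end{gathered}
\end{equation}
This set is finite, since by the Hasse--Minkowski theorem the first condition forces $|\sgn_v q|>n-2i-2$ for some real place $v$.

\begin{mainthm}[Theorem~\ref{main}]
Let $q$ be a quadratic form over a number field $F$.
Suppose that the Witt indices of $q$ at any two real places differ by at most $2$, or that $\dim q\le 13$.
Then $\CH(Q)$ is finitely generated, and for every $e$
$$\Tors\CH_e(Q)\simeq\bigoplus_{\substack{(i,t)\in\Sigma(q)\\ i+2^t-1=e}}\Z/2 .$$
A cycle on $Q$ is rationally equivalent to zero as soon as this is the case over every archimedean completion of $F$.
\end{mainthm}

The hypothesis is empty if $F$ has at most one real place.
Over a totally real field it holds, for example, for all totally definite forms, and for the forms that define the standard arithmetic hyperbolic manifolds and the orthogonal Shimura varieties.
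For the remaining forms we show that the torsion contains the group above (Proposition~\ref{lower}), but we do not prove that it is finite.

The proof has an arithmetic part and a geometric part.
In the first we subtract from $q$ Pfister forms with prescribed signatures, and bound the anisotropic dimension of the difference by the Hasse--Minkowski theorem.
This technique is taken from \cite[Section~5]{BSZ}.
It yields a Pfister form $\pi$ and a form $p$ of smaller dimension such that $q+p=\pi$ in the Witt ring.
If $q$ is a Pfister neighbor, the quadrics of $q$ and $p$ are related by Rost's motivic decomposition.
In general there is no such decomposition.
The geometric part shows that the resulting bound on the Chow group nevertheless survives when $q$ contains a neighbor of $\pi$ of codimension at most $2$ (Proposition~\ref{upper} and Lemma~\ref{arith}).
It rests on a vanishing theorem for affine Pfister quadrics (Proposition~\ref{sphere}), which we deduce from the computations of Orlov, Vishik and Voevodsky.

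\section{Chow groups of Rost motives}\label{s:rost}

Throughout this section the base field $F$ has characteristic $0$.
We put $\Ch=\CH/2$.
On a quadric, $h$ is the class of a hyperplane section, and $l_i$ is the class of a linear subspace of dimension $i$.
The quadric of a form of dimension at most $1$ is empty.

If $q\simeq q_0\perp \ell\,\HH$, then by \cite[Proposition~2]{Ro98} the Chow motives of the corresponding quadrics satisfy
\begin{equation}\label{isotr}
M(Q)\simeq M(Q_0)(\ell)\oplus\bigoplus_{i=0}^{\ell-1}\big(\Z(i)\oplus\Z(\dim Q-i)\big),
\end{equation}
where the Tate summands are given by $l_i$ and $h^i$.
The group $\CH_0$ of an anisotropic quadric is infinite cyclic, generated by any point of degree $2$ \cite[Corollary~71.4]{EKM}.
The Picard group of a quadric is torsion-free as well, so quadrics of dimension at most $2$ have torsion-free Chow groups.

Let $\pi$ be an anisotropic $r$-fold Pfister form, $r\ge2$, with quadric $P$.
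Its Rost motive $R$ is the image of a projector $\rho\in\CH(P\times P)$ with $\rho^*(1)=1$, and $R_\Fbar\simeq\Z\oplus\Z(2^{r-1}-1)$.
If $\pi\simeq q\perp p$ and $m=\dim q-2^{r-1}>0$, then
\begin{equation}\label{neighbor}
M(Q)\simeq M(Y)(m)\oplus\bigoplus_{i=0}^{m-1}R(i),
\end{equation}
where $Y$ is the quadric of $p$. Moreover,
\begin{equation}\label{chrost}
\CH_e(R)\simeq\begin{cases}
\Z&\text{if $e=0$ or $e=2^{r-1}-1$},\\
\Z/2&\text{if $e=2^t-1$ with $1\le t\le r-2$},\\
0&\text{otherwise}.
\end{cases}
\end{equation}
For both facts see \cite[Sections~7 and~8]{KM02}. In particular, $\dim_{\F_2}\Ch(R)=r$.

We shall detect torsion by the characteristic number that occurs in Rost's degree formula.
Let $\Omega_*$ be algebraic cobordism and $\LL$ the Lazard ring, so that $\CH_*=\Omega_*/\LL_{>0}\Omega_*$ (see \cite{LM}).
We write $\int$ for the push-forward to the point.
For $e=2^t-1$, $t\ge1$, the additive Chern number $s_e\colon\LL_e\to\Z$ takes even values and vanishes on products of two elements of positive dimension.
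Let $T$ be a smooth projective variety without zero-cycles of odd degree.
Then $s_e(\int y)$ is divisible by $4$ for every $y\in\LL_{>0}\Omega_*(T)$ of dimension $e$.
Hence $y\mapsto s_e(\int y)/2$ induces a homomorphism
$$\eta\colon\Ch_e(T)\to\Z/2 .$$

For a single Pfister form the following lemma is contained in the work of Vishik and Yagita \cite{VY}.

\begin{lem}\label{point}
Let $T$ be the product of the quadrics of a non-empty finite family of anisotropic $r$-fold Pfister forms.
Let $e=2^t-1$ with $1\le t\le r-2$, and suppose that these forms have a common subform of dimension $e+2$.
Then there is $y\in\Omega_e(T)$ such that $y_\Fbar=u\cdot[\pt]$, where $u\in\LL_e$ and $s_e(u)\equiv2\pmod 4$.
The image of $y$ in $\CH(T)$ is fixed by the product of the Rost projectors.
\end{lem}

\begin{proof}
The product of the Rost projectors lifts to a projector $\tilde\rho\in\Omega(T\times T)$; see \cite[Section~2]{VY}.
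Let $W$ be the quadric of the common subform, embedded diagonally in $T$, and put $y=\tilde\rho_*[W]$.
By the graded Nakayama lemma the $\LL$-module $\tilde\rho_*\Omega(T_\Fbar)$ is generated in dimension $0$ and in dimensions at least $2^{r-1}-1>e$.
Therefore $y_\Fbar=u\cdot[\pt]$ with $u=\int y=\int\tilde\rho^*(1)\cdot[W]$.
Since $\tilde\rho^*(1)-1\in\LL_{>0}\Omega(T)$, we get
$$s_e(u)\equiv s_e(W)=2(e+2-2^e)\equiv2\pmod4 .\qedhere$$
\end{proof}

In particular, we recover the following known fact:
\begin{equation}\label{stable}
\CH(R)\to\CH(R_E)\ \text{ is surjective if $\pi_E$ is anisotropic.}
\end{equation}
Indeed, the torsion classes in \eqref{chrost} are detected by $\eta$.
The two other generators are a point of degree $2$ and the fundamental class of the quadric $Q$ in \eqref{neighbor} for $m=1$.

\section{Construction of some torsion cycles}

Here $q$ is an arbitrary form of dimension $n$ over a number field $F$.
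We use the Hasse--Minkowski theorem in the form
\begin{equation}\label{hm}
\dim q_\an=\max_v\,\dim(q_v)_\an .
\end{equation}
The local term is $|\sgn_vq|$ if $v$ is real, and it is at most $4$ otherwise.

In particular, the anisotropic part of $q$ over $F(\sqrt{-1})$ has dimension at most $4$.
By \eqref{isotr} the Chow group of $Q$ over this field is torsion-free. Taking norms we obtain
\begin{equation}\label{exp}
2\cdot\Tors\CH(Q)=0 .
\end{equation}

\begin{lem}\label{index}
Let $(i,t)\in\Sigma(q)$.
There is a non-empty finite family of anisotropic $(t+2)$-fold Pfister forms, all containing $\langle1,1\rangle^{\otimes(t+1)}$, such that $i_W(q_{F(T)})>i$ for the product $T$ of their quadrics.
\end{lem}

\begin{proof}
By \eqref{sigma} and \eqref{hm} the field $F$ has a real place.
For every real place $v$ choose $a_v\in F^*$ that is positive at $v$ and negative at the other real places, and put
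$$\pi^{(v)}=\langle1,1\rangle^{\otimes(t+1)}\otimes\langle1,a_v\rangle .$$
This form is definite at $v$ and hyperbolic at all other places.
Choose integers $m_v$ with $|\sgn_vq-2^{t+2}m_v|\le n-2i-2$.
At every place the Witt class $q-\sum_v m_v\pi^{(v)}$ has anisotropic dimension at most $n-2i-2$.
By \eqref{hm} the same is true over $F$.
Over $F(T)$ this class coincides with that of $q$.
\end{proof}

\begin{prop}\label{lower}
There are classes $z_{i,t}\in\Tors\CH_{i+2^t-1}(Q)$, indexed by $(i,t)\in\Sigma(q)$, whose images in $\bigoplus_{v\text{ \rm real}}\Ch(Q_v)$ are linearly independent.
\end{prop}

\begin{proof}
Fix $(i,t)$. Take $T$ as in Lemma~\ref{index} and $y\in\Omega_{2^t-1}(T)$ as in Lemma~\ref{point}.
Let $\Gamma\in\Omega(T\times Q)$ be a lift of the closure of an $i$-dimensional linear subspace of $Q_{F(T)}$, and put $\tilde z_{i,t}=\Gamma_*(y)$. Then
\begin{equation}\label{zbar}
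(\tilde z_{i,t})_\Fbar=u_{i,t}\cdot\lambda_{i,t},
\end{equation}
where $s_{2^t-1}(u_{i,t})\equiv2\pmod4$, and $\lambda_{i,t}=\Gamma_*[\pt]\in\Omega_i(Q_\Fbar)$ lifts a cycle of degree $1$.
Let $z_{i,t}$ be the image of $\tilde z_{i,t}$ in $\CH(Q)$.
It vanishes over $\Fbar$, so it is a torsion class.

Consider a non-empty sum $z$ of distinct classes $z_{i',t'}$ of the same dimension.
The indices $i'$ are then distinct. Let $(i,t)$ be the pair with the largest one.
By \eqref{sigma} and \eqref{hm} there is a real place $v$ with $i_W(q_v)\le i$.
Hence $Q_v$ has a smooth anisotropic plane section $Q'$ of codimension $i$.
The restriction of $\lambda_{i',t'}$ to $Q'$ vanishes for $i'<i$ by dimension reasons, and it is a zero-cycle of degree $1$ for $i'=i$.
As $\int$ can be computed over an algebraic closure, \eqref{zbar} gives $\eta(z|_{Q'})=1$.
Thus $z$ is non-zero in $\Ch(Q_v)$.
\end{proof}

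\section{Cohomology of affine Pfister quadrics}\label{s:sphere}

We return to an arbitrary field $F$ of characteristic $0$.
Fix an anisotropic $r$-fold Pfister form $\pi$, $r\ge2$, with quadric $P$ and symbol $\alpha\in K^M_r(F)/2$.

For a cycle module $M$ in the sense of Rost \cite{Ro96} and a variety $X$, let $C(X,M)$ be the cycle complex. Its terms are
$$C_e(X,M)_j=\bigoplus_{\dim x=e}M_j(F(x)),$$
and the differential lowers both $e$ and $j$ by $1$.
Its homology groups are denoted by $A_e(X,M)_j$, and an upper index refers to codimension.
Thus $A_e(X,K^M)_0=\CH_e(X)$.
Chow correspondences act on these groups, so \eqref{isotr} applies to them.

For a field extension $E/F$ put
$$N(E)=\{x\in K^M_*(E)\mid \alpha x=0\text{ in }K^M_*(E)/2\},\qquad \K(E)=K^M_*(E)/N(E).$$
Both are cycle modules, and $N_1(E)$ is the group of non-zero values of $\pi_E$.
We call a point $x$ {\em $\pi$-split} if $\pi$ is hyperbolic over $F(x)$, that is, if $\K(F(x))=0$.
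For instance, all points of the quadric of a subform of $\pi$ are $\pi$-split.
Let $\Ch^\pi(X)\subset\Ch(X)$ be the span of the subvarieties whose generic point is $\pi$-split. Then
\begin{equation}\label{quot}
A_*(X,\K)_0=\Ch(X)/\Ch^\pi(X).
\end{equation}
Quotients of this kind are studied in Vishik's theory of isotropic motives \cite{Vi22}.

We work in Voevodsky's triangulated category of motives with $\Z/2$-coefficients.
Let $\X_\alpha$ be the motive of the \v Cech simplicial scheme of $P$, and let $\tX_\alpha$ be the cone of $\X_\alpha\to\Z/2$.
For a motive $M$ we put
$$H^{(k)}(M)=\bigoplus_j\Hom(M,\Z/2(j)[j+k]).$$
For a finite set $I$ of non-negative integers, $\mathsf Q_I$ is the composition of the Milnor operations $\mathsf Q_i$, $i\in I$.
The following statement is a part of the computation of the cohomology of $\tX_\alpha$, due to Orlov--Vishik--Voevodsky and Yagita.

\begin{prop}[\cite{OVV}, \cite{Ya05}; see {\cite[Theorem~3.2.25]{SV}}]\label{ovv}
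We have $H^{(k)}(\tX_\alpha)=0$ for $k\le1$, and there is a natural identification
$$H^{(2)}(\tX_\alpha)=\ker\big(K^M_*(F)/2\to K^M_*(F(P))/2\big)=\alpha\cdot K^M_*(F)/2 .$$
Let $\gamma_\alpha$ correspond to $\alpha$.
For $2\le k\le 2^r+1$ write $k=2+\sum_{i\in I}2^i$.
Then $H^{(k)}(\tX_\alpha)$ is a free $\K(F)$-module generated by $\mathsf Q_I(\gamma_\alpha)$.
\end{prop}

\begin{prop}\label{sphere}
Let $b\in F^*$, and let $S$ be the affine quadric $\pi(x)=b$. Then
$$A^0(S,\K)=\K(F)/\{b\}\K(F)\quad\text{and}\quad A^s(S,\K)=0\ \text{ for }\ 0<s<2^r-1 .$$
\end{prop}

\begin{proof}
The projective closure $\overline S$ is the quadric of $\pi\perp\langle-b\rangle$.
Its points at infinity are $\pi$-split, so $C(S,\K)=C(\overline S,\K)$.
Let $P'$ be the quadric of the pure subform of $\pi$, and put $\beta=\alpha\cdot\{b\}$.
If $\beta=0$, then $M(\overline S)\simeq\Z\oplus M(P')(1)\oplus\Z(2^r-1)$ by \eqref{isotr}, and the assertion follows.

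Suppose that $\beta\ne0$.
By \eqref{neighbor} we have $M(\overline S)\simeq R_\beta\oplus M(P')(1)$, where $R_\beta$ is the Rost motive of $\beta$, and $M(P')\otimes\tX_\alpha=0$.
Since $\beta$ vanishes wherever $\alpha$ does, $\tX_\beta\otimes\tX_\alpha=\tX_\beta$.
Thus we have an exact triangle
$$\X_\beta\otimes\tX_\alpha\to\tX_\alpha\to\tX_\beta .$$
The second arrow pulls $\gamma_\beta$ back to $\{b\}\gamma_\alpha$, and the Milnor operations are $K^M_*(F)$-linear.
By Proposition~\ref{ovv} the map $H^{(k)}(\tX_\beta)\to H^{(k)}(\tX_\alpha)$ is therefore injective for $k\le2^r+1$, with image $\{b\}H^{(k)}(\tX_\alpha)$.
Consequently $H^{(k)}(\X_\beta\otimes\tX_\alpha)$ is its cokernel for $k\le 2^r$. In particular, this group vanishes for $k\le1$.
Now tensor the exact triangle
$$\X_\beta(2^r-1)[2^{r+1}-2]\to R_\beta\to\X_\beta$$
of \cite[Theorem~4.4]{Vo03} with $\tX_\alpha$.
The first term does not contribute to $H^{(k)}$ for $k\le2^r$, and we obtain
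\begin{equation}\label{const}
H^{(k)}(M(\overline S)\otimes\tX_\alpha)=H^{(k)}(\tX_\alpha)/\{b\}H^{(k)}(\tX_\alpha)\qquad\text{for }k\le2^r .
\end{equation}

Consider the coniveau spectral sequence
$$E_1^{s,k}=\bigoplus_{x\in\overline S,\ \operatorname{codim}x=s}H^{(k)}\big((\tX_\alpha)_{F(x)}\big)\Longrightarrow H^{(s+k)}(M(\overline S)\otimes\tX_\alpha),$$
with differentials $E_j^{s,k}\to E_j^{s+j,k-j+1}$.
The rows with $k\le1$ are zero.
For $2\le k\le2^r+1$, multiplication by $\mathsf Q_I(\gamma_\alpha)$ maps the complex $C(\overline S,K^M/2)$ to the $k$-th row.
By Proposition~\ref{ovv}, applied over the fields $F(x)$, it identifies this row with $C(\overline S,\K)$.
So $E_2^{s,k}=A^s(\overline S,\K)$ in this range.

For $k=2$ formula \eqref{const} gives the asserted value of $A^0$.
It then shows that the edge map $H^{(k)}(M(\overline S)\otimes\tX_\alpha)\to E_2^{0,k}$ is bijective for all $k\le2^r$.
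Hence all differentials starting at these terms vanish, and $E_\infty^{s,2}=0$ for $0<s\le2^r-2$.
We conclude by induction on $s$.
No differential starts at $E^{s,2}$.
A differential ending there starts at $E^{s-j,j+1}$ with $2\le j\le s$.
It vanishes by the induction hypothesis if $j<s$, and by what we have just seen if $j=s$.
Thus $A^s(\overline S,\K)=E_\infty^{s,2}=0$.
\end{proof}

\section{Quadrics close to Pfister neighbors}\label{s:upper}

We keep the notation of Section~\ref{s:sphere}.
Let $q$ and $p$ be anisotropic forms over $F$ such that
\begin{equation}\label{setup}
\pi\perp-p\simeq q\perp\ell\,\HH,\qquad\dim p=\ell+c,\qquad c\in\{1,2\},\qquad c\le\ell<2^{r-1},
\end{equation}
and put $m=2^{r-1}-\ell=(\dim q-\dim p)/2$.
The forms $\pi$ and $p$ have a common subform of dimension $\ell$.
Its complement $\varphi$ in $\pi$ is a Pfister neighbor, and is a subform of codimension $c$ in $q$.

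Let $Q$ and $Y$ be the quadrics of $q$ and $p$.
The aim of this section is to prove the following substitute for decomposition \eqref{neighbor}.

\begin{prop}\label{upper}
Suppose that
\begin{enumerate}
\item the map $A_e(Y,K^M)_1\to A_e(Y,\K)_1$ is surjective for every $e\ge1$;
\item $\dim_{\F_2}A_*(Y,\K)_0\ge c$.
\end{enumerate}
Then $\dim_{\F_2}\Ch(Q)\le mr+\dim_{\F_2}\Ch(Y)$.
\end{prop}

Instead of $Q$ we study the isotropic quadric $X$ given by $\pi(x)=p(y)$.
It contains $P$ and $Y$ as the plane sections $y=0$ and $x=0$.
Let $B=\PP^{\ell+c-1}$ be the ambient space of $Y$, put $U=B\setminus Y$, and consider the flat morphism
$$f\colon X\setminus P\to B,\qquad(x:y)\mapsto y .$$
On $U$ the form $p$ defines, locally and up to squares, an invertible function $b$.
The fiber $X_y$ of $f$ is the affine quadric $\pi(x)=b(y)$ if $y\in U$.
If $y\in Y$, it is the affine cone over $P$, and all its points except possibly the vertex are $\pi$-split.

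We abbreviate $C(-,\K)$ to $C(-)$.
All points of $P$ are $\pi$-split, so $C(X)=C(X\setminus P)$, and $f^*$ maps $C(B)$ to $C(X)$.
For the same reason $C(X)$ is also the complex of the blow-up of $X$ along $P$, which is proper over $B$.
Hence there is a morphism of complexes $f_*\colon C(X)\to C(B)$.
By \eqref{isotr},
\begin{equation}\label{ends}
A^s(X,\K)=\K(F)\cdot h^s\quad\text{and}\quad A_s(X,\K)=\K(F)\cdot l_s\qquad\text{for }s<\ell,
\end{equation}
and these modules are free. Moreover,
\begin{equation}\label{zero}
A_\ell(X,\K)_0=A_0(Q,\K)_0=0,
\end{equation}
because $\CH_0(Q)$ is generated by a point of the quadric of $\varphi$.

\begin{lem}\label{middle}
Let $1\le e\le\dim Y$ and $j\in\{0,1\}$. The kernel of the push-forward
$$\deg\colon A_e(Y,\K)_j\to A_e(B,\K)_j=\K_j(F)$$
is $\K_j(F)\cdot h^{\dim Y-e}$.
In particular, $A_*(Y,\K)_0$ is spanned by the powers of $h$.
\end{lem}

\begin{proof}
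Multiplication by $\{b\}$ is an endomorphism of the complex $C(U)$.
Let $D$ be its image and $\overline C$ its cokernel.
Let $D'$ be the kernel of the surjection $C(B)\to C(U)\to D$.

\smallskip
\noindent\textit{1st step: the map $A^s(B,\K)\to H^s(\overline C)$ is bijective for $s<\ell$.}
The symbol $\alpha\{b\}$ vanishes over the function field of $X_y$ for $y\in U$, and so does $\alpha$ for $y\in Y$.
Hence $f^*$ factors through a morphism $\overline C\to C(X)$.
Filter both complexes by the codimension of $y$ in $B$.
On the graded pieces we get the maps
$$\K(F(y))/\{b\}\K(F(y))\to C(X_y)\quad(y\in U),\qquad 0\to C(X_y)\quad(y\in Y).$$
They are bijective on cohomology in codimensions less than $2^r-1$.
For $y\in U$ this is Proposition~\ref{sphere}, and for $y\in Y$ the complex $C(X_y)$ is concentrated at the vertex.
It follows that $H^s(\overline C)\simeq A^s(X,\K)$ for $s<2^r-1$, and it remains to use \eqref{ends}.

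\smallskip
\noindent\textit{2nd step: the map $H_e(D')_0\to A_e(B,\K)_0$ is injective for $e\le\ell$.}
The symbol $\alpha\{b\}$ vanishes at every point of $f^{-1}(U)$.
By the projection formula $f_*$ takes values in $D'$.
If a point $y$ contributes to $D'$ in degree $j=0$, then either $y\in Y$, or $\pi$ represents $b$ over $F(y)$.
In both cases $X_y$ has a rational point.
Thus $f_*\colon A_e(X,\K)_0\to H_e(D')_0$ is surjective.
For $e=\ell$ the source is zero by \eqref{zero}.
For $e<\ell$ it is generated by $l_e$.
We can choose this subspace inside the diagonal of the common subform of $\pi$ and $p$, and then its image in $A_e(B,\K)_0=\Z/2$ is non-zero.

\smallskip
\noindent\textit{3rd step.}
Let $u\in A_e(Y,\K)_j$ satisfy $\deg u=0$.
Then $u=\partial w$ for some $w\in A_{e+1}(U,\K)_{j+1}$.
The codimension of $w$ is $\ell+c-2-e<\ell$.
By the first step we may subtract from $w$ a class coming from $B$, and assume that $w$ comes from $H_{e+1}(D)_{j+1}$.
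Consider the exact sequence
$$A_{e+1}(B,\K)_j\xrightarrow{\{b\}}H_{e+1}(D)_{j+1}\to H_e(D')_{j-1}\to A_e(B,\K)_{j-1}.$$
For $j=0$ the third group is zero.
For $j=1$ the last map is injective by the second step, as $e\le\dim Y\le\ell$.
Therefore $w=\{b\}\cdot a\cdot[\Pi\cap U]$, where $a\in\K_j(F)$ and $\Pi\subset B$ is a general linear subspace of dimension $e+1$.
Hence $u=a\cdot[\Pi\cap Y]$.

As $Y$ is anisotropic, all cycles on $Y$ have even degree, and $\CH_0(Y)$ is generated by a power of $h$.
This gives the opposite inclusion and the last assertion.
\end{proof}

\begin{lem}\label{nonsplit}
We have $\dim_{\F_2}A_*(X,\K)_0\le2\ell+c$.
\end{lem}

\begin{proof}
By \eqref{ends} and \eqref{zero} the groups $A_e(X,\K)_0$ with $e\le\ell$ have total dimension $\ell$.
Since $\dim_{\F_2}\Ch(B)=\ell+c$, it suffices to show that $A_e(X,\K)_0$ is contained in the image of $f^*$ for $e>\ell$.

Let $W\subset X$ be a subvariety of dimension $e>\ell$ whose generic point is not $\pi$-split, and let $y\in B$ be the image of this point.
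Then $y\in U$, because $\dim Y\le\ell$.
We argue by induction on $\dim y$.
If $W_y=X_y$, then $[W]$ is in the image of $f^*$.
Otherwise it is enough to prove that $[W_y]=0$ in $A_*(X_y,\K)_0$, for then $[W]$ is a sum of classes of subvarieties lying over points of smaller dimension.

If $\dim W_y>0$, this follows from Proposition~\ref{sphere}.
If $\dim W_y=0$, then $y$ is the generic point of $B$, since $\dim B\le\ell+1$.
The form $p$ is not a subform of $\pi$, as $i_W(\pi\perp-p)=\ell<\dim p$.
By the subform theorem \cite[Theorem~IX.2.8]{Lam} the projective closure of $X_y$ is anisotropic.
So its group of zero-cycles is generated by a point of $P_{F(y)}$, and again $[W_y]=0$.
\end{proof}

It remains to bound $\Ch^\pi(X)$.
Let $G$ be a connected component of the variety of maximal totally isotropic subspaces of $\pi$.
It has a point exactly over the fields that split $\pi$, and it is stably birational to $P$.
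In particular, the degree map is injective on $\CH_0(G_E)$ for every extension $E/F$, and all zero-cycles on $G$ have even degree.
By Springer's theorem, for every variety $V$,
\begin{equation}\label{image}
\Ch^\pi(V)=\operatorname{Im}\big(\pr_*\colon\Ch(G\times V)\to\Ch(V)\big).
\end{equation}
Composing $\rho$ with the graphs of rational maps $G\dashrightarrow P$ and $P\dashrightarrow G$, we get a correspondence $\sigma\in\CH(G\times G)$ of multiplicity $1$ that factors through $R$.
Let $\delta$ denote the difference of the push-forwards along the two projections $G\times G\times V\to G\times V$.

\begin{lem}\label{kernel}
Under assumption~{\rm(1)} of Proposition~\ref{upper}, the kernel of $\pr_*\colon\Ch(G\times Y)\to\Ch(Y)$ is spanned by the image of $\delta$ and the classes $g\times h^i$, where $g\in\Ch(G)$ and $i\ge0$.
\end{lem}

\begin{proof}
Let $\Delta$ be the span of these classes. It is clearly contained in the kernel.
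For $w\in\Ch(G\times Y)$ we have $\delta(g\times w)=g\times\pr_*(w)$, because the push-forward of $g$ to the point is even.
By Lemma~\ref{middle}, \eqref{quot} and \eqref{image} it follows that
\begin{equation}\label{products}
g\times x\in\Delta\qquad\text{for all }g\in\Ch(G),\ x\in\Ch(Y).
\end{equation}

We claim that $[W]\in\Delta$ for every subvariety $W\subset G\times Y$ whose image $V\subset Y$ has smaller dimension than $W$.
Put $E=F(V)$, and let $\omega\in\Ch(G_E)$ be the class of the generic fiber of $W\to V$.
If $G_E$ has a rational point $x$, then $\omega=\delta(\omega\times x)$.
Otherwise $\omega-\sigma_*\omega=\delta(\sigma\cdot(\omega\times1))$, and $\sigma_*\omega$ is defined over $F$ by \eqref{stable}.
Take closures and use \eqref{products}.
In both cases $[W]$ is congruent modulo $\Delta$ to a cycle lying over a proper closed subset of $V$.
The claim follows by induction on $\dim V$.

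Now let $\zeta$ be an $e$-dimensional cycle on $G\times Y$ with $\pr_*[\zeta]=2x$ in $\CH(Y)$.
Subtracting the product of a point of degree $2$ with $x$, we may assume that $\pr_*[\zeta]=0$.
The cycle $\pr_*\zeta$ belongs to $C_e(Y,N)_0$.
In the exact sequence
$$A_{e+1}(Y,K^M)_1\to A_{e+1}(Y,\K)_1\to A_e(Y,N)_0\to\CH_e(Y)$$
the last map is injective by assumption~(1).
So $\pr_*\zeta$ is the boundary of an element of $C_{e+1}(Y,N)_1$.
Over any field, a non-zero value of $\pi$ is a norm from an extension of degree at most $2$ that splits $\pi$.
Hence this element lifts to $C_{e+1}(G\times Y,K^M)_1$.
Changing $\zeta$ by a rational equivalence, we may thus assume that $\pr_*\zeta=0$ as a cycle.

For every $e$-dimensional point $y\in Y$ the fiber of $\zeta$ is now a zero-cycle of degree $0$ on $G_{F(y)}$, so it is rationally trivial.
Therefore $\zeta$ is rationally equivalent to a combination of subvarieties as in the claim.
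\end{proof}

The lines joining a point of $P$ to a point of $Y$ lie in $X$, and they form a $\PP^1$-bundle over $P\times Y$.
The pull-back to this bundle followed by the push-forward to $X$ is a homomorphism
$$J\colon\Ch_e(P\times Y)\to\Ch_{e+1}(X).$$

\begin{lem}\label{join}
For all $x\in\Ch(Y)$, $x'\in\Ch(P)$ and $i\ge0$ we have $J(h^i\times x)=0$ and $J(x'\times h^i)=0$.
\end{lem}

\begin{proof}
The restriction of $J(1\times x)$ to $X\setminus P$ is the pull-back under $f$ of the image of $x$ in $\Ch(B)$.
This image is zero because $Y$ is anisotropic.
As $J(1\times x)$ has dimension greater than $\dim P$, it is zero.
On the $\PP^1$-bundle, the difference of the hyperplane classes of $X$ and of $P$ is the class of the section that is mapped to $Y$.
Hence $h\cdot J(z)-J((h\times1)z)$ is the push-forward of $z$ along $P\times Y\to Y\subset X$.
For $z=h^i\times x$ this push-forward vanishes because $P$ is anisotropic.
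The first equality follows by induction on $i$.
The second one is obtained by exchanging the roles of $P$ and $Y$.
\end{proof}

\begin{lem}\label{split}
Under assumption~{\rm(1)} of Proposition~\ref{upper},
$$\dim_{\F_2}\Ch^\pi(X)\le mr+\dim_{\F_2}\Ch^\pi(Y).$$
\end{lem}

\begin{proof}
Put $d=2^{r-1}-1$.
Let $\Lambda$ be the tautological bundle on $G$, and let $\lambda\in\Ch^d(G\times P)$ be the class of $\PP(\Lambda)$.
Let $g$ be a point of $G$ with residue field $E$.
By \eqref{isotr} the group $\Ch(X_E)$ is spanned by the classes $h^i$ and $l_i$, $0\le i\le d$, and by the cones with vertex $\PP(\Lambda_g)$ over cycles on $Y_E$.
Moreover, for $i\le d$ every $i$-dimensional class of degree $1$ equals $l_i$.

For $i<\ell$ put $\Gamma_i=1\times l_i\in\Ch(G\times X)$.
For $\ell\le i\le d$ put $\Gamma_i=\Gamma_i'\circ\sigma$, where $\Gamma'_i$ is the closure of an $i$-dimensional linear subspace of $X_{F(G)}$.
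The fiber of $\Gamma_i$ over any point of $G$ has degree $1$, so it equals $l_i$.
Induction on the dimension of the image of a subvariety in $G$ now shows that $\Ch(G\times X)$ is spanned by the classes $z\times h^i$ and $(z\times1)\cdot\Gamma_i$ with $z\in\Ch(G)$, and by the fiberwise cones over cycles on $G\times Y$.

Push these classes forward to $X$.
The classes $z\times h^i$ give zero, and so do the classes $(z\times1)\cdot\Gamma_i$ with $i<\ell$.
For each of the $m$ remaining values of $i$ the map $(\Gamma_i)_*$ factors through $\Ch(R)$, which has dimension $r$.
The cones give the image of
$$\theta\colon\Ch(G\times Y)\xrightarrow{\lambda_*}\Ch(P\times Y)\xrightarrow{J}\Ch(X).$$
By \eqref{image} it remains to check that $\theta$ vanishes on the generators of Lemma~\ref{kernel}.
For the classes $z\times h^i$ this follows from Lemma~\ref{join}.

Let $\Lambda_1,\Lambda_2$ and $\lambda_1,\lambda_2$ be the pull-backs of $\Lambda$ and $\lambda$ along the two projections of $G\times G$.
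The complement of $\PP(\Lambda_1)$ in $G\times G\times P$ is an affine bundle over a projective bundle over $G\times G$, whose hyperplane class pulls back to $h$.
By the localization sequence,
$$\lambda_2=\varepsilon\lambda_1+\sum_i z_i\times h^i,\qquad\varepsilon\in\F_2,\quad z_i\in\Ch(G\times G).$$
Comparing degrees in a geometric fiber gives $\varepsilon=1$.
Hence $\lambda_*\delta(w)=(\lambda_1-\lambda_2)_*(w)$ is a sum of classes $h^i\times x_i$ for every $w\in\Ch(G\times G\times Y)$.
Thus $\theta\circ\delta=0$ by Lemma~\ref{join}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{upper}]
By \eqref{isotr}, \eqref{quot} and Lemmas~\ref{nonsplit} and~\ref{split},
$$2\ell+\dim\Ch(Q)=\dim\Ch(X)\le2\ell+c+mr+\dim\Ch^\pi(Y).$$
Assumption~(2) gives $c+\dim\Ch^\pi(Y)\le\dim\Ch(Y)$.
\end{proof}

\section{Proof of the main theorem and some consequences}

\begin{thm}\label{main}
Let $q$ be a quadratic form over a number field $F$.
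Suppose that $|i_W(q_v)-i_W(q_w)|\le2$ for all real places $v$ and $w$, or that $\dim q\le13$.
Then the classes $z_{i,t}$, $(i,t)\in\Sigma(q)$, form a basis of the $\F_2$-vector space $\Tors\CH(Q)$.
The group $\CH(Q)$ is finitely generated, and the map $\CH(Q)\to\prod_{v\mid\infty}\CH(Q_v)$ is injective.
\end{thm}

\begin{proof}
By \eqref{exp} the torsion is an $\F_2$-vector space. Let $\tau(q)$ be its dimension.
The quotient of $\CH(Q)$ by the torsion embeds in $\CH(Q_{\mathbb C})$, so it is free of finite rank.
In view of Proposition~\ref{lower}, all assertions follow from the inequality
\begin{equation}\label{goal}
\tau(q)\le|\Sigma(q)|,
\end{equation}
which we prove by induction on $n=\dim q$.

Removing a hyperbolic plane from $q$ preserves the hypothesis and both sides of \eqref{goal}.
For $n\le4$ we have $\tau(q)=0$.
So let $q$ be anisotropic with $2^{r-1}<n\le2^r$ and $r\ge3$.
After scaling $q$ we may assume that all signatures $s_v=\sgn_vq$ are non-negative.
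By \eqref{hm} there is a real place $w$ with $s_w=n$.

Let $\mathcal S$ be the set of real places with $s_v>2^{r-1}$.
Choose $a\in F^*$ that is positive at the places of $\mathcal S$ and negative at the other real places, and put
$$\pi=\langle1,1\rangle^{\otimes(r-1)}\otimes\langle1,a\rangle,\qquad p=(\pi\perp-q)_\an .$$
The Pfister form $\pi$ is definite at the places of $\mathcal S$ and hyperbolic at all other places.
We write $n'=\dim p$, $m=(n-n')/2$ and $c=i_W(p_w)$, and we denote the quadric of $p$ by $Y$.

\begin{lem}\label{smaller} {\bf (Properties of $p$)}
We have $n'\le2^{r-1}$, $n+n'=2^r+2c$ and $c\le2$.
The form $p$ satisfies the hypothesis of the theorem, and
$$|\Sigma(q)|\ge m(r-2)+|\Sigma(p)| .$$
\end{lem}

\begin{proof}
At every real place, $|\sgn_vp|=\min(s_v,2^r-s_v)\le2^{r-1}$.
Hence $n'\le2^{r-1}$ by \eqref{hm}.
At the place $w$ we get $n'-2c=2^r-n$.

Suppose that the Witt indices of $q$ at the real places differ by at most $2$, that is, $n-4\le s_v\le n$ for all real $v$.
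Then the numbers $|\sgn_vp|$ differ by at most $4$, and they do not exceed $2^r-n+4$.
So $p$ satisfies the hypothesis, and \eqref{hm} gives $n'\le2^r-n+4$, that is, $c\le2$.
Suppose instead that $n\le13$.
Then $n+n'\le12$ if $r=3$.
If $r=4$, then $n+n'$ is an even number not exceeding $21$.
Again $c\le2$, and $n'\le13$.

Let $0\le i<m$, so that $n-2i-2\ge n'$.
At a finite place the forms $q$ and $-p$ are Witt equivalent, and at a real place $s_v\equiv-\sgn_vp\pmod{2^r}$.
Hence $(i,t)\in\Sigma(q)$ for $1\le t\le r-2$.
Now let $(i,t)\in\Sigma(p)$.
For some real place $v$ we have $n'-2i-2<|\sgn_vp|\le2^{r-1}$, which forces $t+2<r$.
The same congruences show that $(i+m,t)\in\Sigma(q)$.
\end{proof}

If $c>0$, then the forms $\pi$, $q$, $p$ satisfy \eqref{setup} with $\ell=n'-c$.

\begin{lem}\label{arith}
If $c>0$, then both assumptions of Proposition~\ref{upper} hold.
\end{lem}

\begin{proof}
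(1) By the Hasse--Minkowski theorem the signs at the places of $\mathcal S$ define an embedding
$$\K_1(F)\hookrightarrow\bigoplus_{v\in\mathcal S}\K_1(F_v)=\bigoplus_{v\in\mathcal S}\Z/2 .$$
Let $u\in A_e(Y,\K)_1$ with $1\le e\le\dim Y$.
By Lemma~\ref{middle} it suffices to find an element of $A_e(Y,K^M)_1$ that has the same degree in $\K_1(F)$.
Let $v\in\mathcal S$.

\smallskip
\noindent\textit{1st case: $i_W(p_v)\le e$.}
Then $p_v$ has a definite subform of codimension $e$, which is similar to a subform of $\pi_v$.
The degree of $u$ over $F_v$ can be computed after restriction to the corresponding plane section, and all points of this section are $\pi$-split.
Hence the $v$-component of $\deg u$ is trivial.

\smallskip
\noindent\textit{2nd case: $i_W(p_v)>e$.}
The algebraic closure of $F$ in $F_v$ is real closed.
So it contains a finite extension $L/F$ with $i_W(p_L)>e$.
Choose $\xi\in L^*$ that is negative for the embedding $L\subset F_v$ and positive for all other real embeddings.
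The norm of $\{\xi\}\cdot l_e\in A_e(Y_L,K^M)_1$ has degree $N_{L/F}(\xi)$, which is negative at $v$ and positive at the other real places.

\smallskip
A suitable sum of these norms has the same degree as $u$.

(2) Let $i<c$. Then $Y_w$ contains a linear subspace $l_i$, and $\deg(h^i\cdot l_i)=1$.
Since $\pi_w$ is anisotropic, it follows from \eqref{image} that every class in $\Ch^\pi(Y)$ has even intersection number with $l_i$.
Thus $h^i\ne0$ in $A_*(Y,\K)_0$.
\end{proof}

We now have
$$\dim_{\F_2}\Ch(Q)\le mr+\dim_{\F_2}\Ch(Y).$$
For $c>0$ this is Proposition~\ref{upper}.
For $c=0$ we have $\pi\simeq q\perp p$, and it follows from \eqref{neighbor} and \eqref{chrost}.
The rank of $\CH(Q)$ is $n$ if $n$ is even and the discriminant of $q$ is trivial, and it is $n-1$ otherwise.
For even $n$ the forms $q$ and $p$ have the same discriminant.
So in all cases the rank of $\CH(Q)$ exceeds that of $\CH(Y)$ by $2m$.
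Using the induction hypothesis and Lemma~\ref{smaller}, we conclude that
$$\tau(q)\le m(r-2)+\tau(p)\le m(r-2)+|\Sigma(p)|\le|\Sigma(q)| .\qedhere$$
\end{proof}

Over the rational numbers the theorem takes the following form.
The Chow group of an isotropic quadric is given by \eqref{isotr}, and there is no torsion for forms of dimension at most $4$.

\begin{cor}\label{rational}
Let $q$ be a definite form of dimension $n\ge5$ over $\Q$, and let $j$ be the least of its Witt indices over the fields of $p$-adic numbers.
Then $\Tors\CH(Q)$ is a direct sum of groups of order $2$.
There is one summand, in dimension $i+2^t-1$, for every pair $(i,t)$ such that
$$0\le i<j,\qquad t\ge1,\qquad\dist(n,2^{t+2}\Z)\le n-2i-2 .$$
The map $\CH(Q)\to\CH(Q_\R)$ is injective.
\end{cor}

The next corollary needs no condition on the signatures.

\begin{cor}
Let $q$ be a quadratic form over a number field.
The group $\CH(Q)$ is torsion-free if and only if $\dim q_\an\le4$.
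\end{cor}

\begin{proof}
By \eqref{isotr} we may assume that $q$ is anisotropic.
If $\dim q\ge5$, then $(0,1)\in\Sigma(q)$, and Proposition~\ref{lower} applies.
The converse was recalled in Section~\ref{s:rost}.
\end{proof}

\begin{rem}
The hypothesis of Theorem~\ref{main} serves only to ensure that $c\le2$ at each step of the induction.
This inequality is used in Lemmas~\ref{middle} and~\ref{nonsplit}.
We do not know whether the classes $z_{i,t}$ generate the torsion for every form over a field with several real places.
\end{rem}

\begin{exple}
Let $q=\langle1,\ldots,1,2\rangle$ be of dimension $16$ over $\Q$.
Its discriminant is non-trivial, so it is not a Pfister neighbor.
Over a $p$-adic field it is Witt equivalent to $\langle-1,2\rangle$.
Thus $j=7$ in Corollary~\ref{rational}, and
$$\Sigma(q)=\{(i,t)\mid 0\le i\le6,\ t=1,2\}.$$
Therefore
$$\Tors\CH_e(Q)\simeq\begin{cases}
\Z/2&\text{if }e=1,2,8,9,\\
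(\Z/2)^2&\text{if }3\le e\le7,\\
0&\text{otherwise}.
\end{cases}$$
Over $\R$ the form $q$ becomes a $4$-fold Pfister form.
By \eqref{neighbor} and \eqref{chrost} the torsion of $\CH(Q_\R)$ has two more summands, in dimensions $8$ and $10$.
So the injection $\Tors\CH(Q)\to\Tors\CH(Q_\R)$ need not be surjective.
\end{exple}

\end{document}
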